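# The differential Abhyankar conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which linear algebraic groups are monodromy groups of stratified bundles on a given smooth affine curve over an algebraically closed field $k$ of characteristic $p$. For $k\ne\overline{\mathbb F}_p$ this proves the differential Abhyankar conjecture of Matzat and van der Put. For $k=\overline{\mathbb F}_p$, where the conjecture is known to fail, we find the exact obstruction. For reductive groups over large fields we also prove a stronger form, with finite local monodromy. The geometric input is a version, for amalgams of finite groups, of the construction of stratified bundles due to Gieseker and Lavanda.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p>0$. Let $X$ be the complement of $r\ge1$ points in a smooth connected projective curve $\bar X$ of genus $g$, and put
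$$d=2g+r-1.$$
Let $\Pi(X)$ be the Tannaka group of the category of stratified bundles on $X$ [Gi2, dS].

Algebraic groups are smooth and affine, but need not be connected. Such a group $G$ *occurs on $X$* if it is a quotient of $\Pi(X)$. Equivalently, $G$ is the Galois group of an iterative differential module with no singularity on $X$. Let $p(G)$ be the closed subgroup generated by the unipotent elements. We call $G$ *quasi-$p$* if $G=p(G)$.

**Differential Abhyankar conjecture** ([MP1]; [vdP, Question 1.2]). *$G$ occurs on $X$ if and only if $G/p(G)$ does.*

### Previous results

* For finite $G$ this is Abhyankar's conjecture, proved by Raynaud [Ra] and Harbater [Ha]. Pop [Po] extended it to embedding problems.
* For connected $G$ it is due to Matzat and van der Put [MP1, Cor. 7.7], with a detailed proof by Röscheisen (Maurischat) [Rö, Thm. 9.12].
* If extra singularities are allowed, every group occurs [MP2], and embedding problems with reduced kernel are properly solvable (Ernst [Er]).
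* Over $\overline{\mathbb F}_p$ there are counterexamples on $\mathbb A^1$, found by Röscheisen for $p=2$ [Rö, Thm. 9.1] and by van der Put for all $p$ [vdP, §2.3]. They refute the solution for $\mathbb A^1$ claimed in [MP2, Thm. 8.11]. They disappear over larger fields.

Van der Put [vdP] records that the non-connected case is unresolved even on $\mathbb A^1$. He also asks which groups with $p(G)=1$ occur [vdP, Question 1.1]. He answers this for commutative groups, and otherwise treats only the case $\dim G\le\operatorname{rank}\mathcal O(X)^*/k^*$.

### New results

We answer both questions for all $G$, $X$ and $k$.

**Theorem A.** *Let $k\neq\overline{\mathbb F}_p$. The following are equivalent:*

1. *$G$ occurs on $X$;*
2. *$G/p(G)$ occurs on $X$;*
3. *$G/p(G)$ has a Zariski dense subgroup generated by $d$ elements.*

The proof makes (3) explicit.

* On $\mathbb A^1$ it says that $G$ is quasi-$p$.
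* On $\mathbb G_m$ it says that $G/p(G)$ is commutative with cyclic component group. (So the sufficient condition in [vdP, §2.2] must exclude $X=\mathbb G_m$.)
* On every other affine curve it says that the finite group $\pi_0(G/p(G))$ is generated by $d$ elements.

For the remaining field, put
$$H=\pi_0(G),\qquad M(G)=\operatorname{Hom}(G^\circ,\mathbb G_m)\otimes\mathbb Q .$$
Then $M(G)$ is a $\mathbb Q[H]$-module, and its simple submodules are called its *constituents*. For a simple $\mathbb Q[H]$-module $V$, let $\bar V$ be the semisimplified reduction mod $p$ of an $H$-stable lattice. Call $V$ *critical* if $p(H)$ acts trivially on $\bar V$. Equivalently, $p(H)$ acts on $V$ through a $p$-group.

**Theorem B.** *Let $k=\overline{\mathbb F}_p$. Then $G$ occurs on $X$ if and only if there is a surjection $\pi_1(X)\to H/p(H)$ for which*
$$H^1_c(X,\bar V)\neq0\quad\text{for every critical constituent }V\text{ of }M(G).$$
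*In particular, a quasi-$p$ group $G$ fails to occur exactly when $r=1$, the curve $\bar X$ has $p$-rank $0$, and $M(G)$ has a critical constituent.*

Call $\rho:\Pi(X)\to G$ *potentially unramified* if there is a connected finite étale cover $Y'\to X$, with smooth completion $\bar Y'$, such that $\Pi(Y')\to G$ factors through $\Pi(\bar Y')$. The local monodromy groups of such a $\rho$ are finite.

**Theorem C.** *Suppose that $k$ has infinite transcendence degree over $\mathbb F_p$ and that $G^\circ$ is reductive. Then $G$ is a potentially unramified quotient of $\Pi(X)$ if and only if $G/p(G)$ is.*

For example, over an uncountable field every connected semisimple group occurs on $\mathbb A^1$ with finite monodromy at infinity. Reductivity cannot simply be dropped, because $\mathbb G_a$ occurs on no projective curve [dS, Cor. 16].

### Method

Gieseker [Gi1] attached stratified bundles on a Mumford curve to representations of its Schottky group; see also [dS, vdP]. Lavanda [La] removed the assumption of total degeneration. She assembles finite covers of the components of a degenerate curve into one infinite covering, with group $\mathbb Z^{*s}*G_1*\dots*G_N$. She then descends a constant stratified bundle in two stages, first along a torsion-free subgroup of finite index and then along a finite Galois cover.

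In §3 we carry out this idea on a prescribed affine curve, replacing free products by amalgams along $p$-groups. The pieces are fitted together by the approximation technique of Raynaud and Pop. Finite quotients of the amalgams give the covers needed for all three theorems. Their Zariski dense representations give the semisimple monodromy in Theorem C.

Tori are treated in §4. In §5 a lacunary construction, in the spirit of [MP1], adds connected quasi-$p$ normal subgroups over any field, without control of local monodromy. The theorems are proved in §§6–7.

## 2. Preliminaries

We use the following known results.

* **(F1)** The profinite group $\pi_1(X)$ is projective [Se1, Prop. 1]. Its maximal prime-to-$p$ quotient is the prime-to-$p$ completion of the free group $F_d$ [SGA1, XIII 2.12].
* **(F2)** Every algebraic group over $k$ has a finite subgroup meeting all its components [BS, Lemme 5.11], [Br, Thm. 1.1].
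* **(F3)** Every finite quasi-$p$ group is a quotient of $\pi_1(\mathbb A^1_k)$ [Ra].
* **(F4)** If $k\ne\overline{\mathbb F}_p$, the $k$-points of a nonzero abelian variety form a group of infinite rank [FJ, Thm. 10.1].

We also use that $\Pi(Y)\to\Pi(\bar Y)$ is surjective for a smooth connected curve $Y$ [vdP, §2.1]. Homomorphisms from $\Pi(X)$ to a finite group are the same as homomorphisms from $\pi_1(X)$.

### Stratified torsors

Write $X_n=(X,\mathcal O_X^{p^n})$ for the $n$-th Frobenius twist. A stratified bundle is a sequence of vector bundles on the $X_n$, each identified with the pull-back of the next. A *stratified $G$-torsor* is likewise a sequence of $G$-torsors $\mathcal P_n$ on $X_n$ with isomorphisms $\sigma_n:\mathcal P_{n+1}|_{X_n}\to\mathcal P_n$.

Fix a base point $x\in X(k)$, with completed local ring $k[[t]]$. Homomorphisms $\rho:\Pi(X)\to G$ correspond to stratified $G$-torsors with a point $e\in\mathcal P_0(k)$ above $x$.

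The point $e$ determines points $e_n\in\mathcal P_n(k)$. Pulling back $e_n$ gives a section of $\mathcal P_0$ over $k[t]/(t^{p^n})$. These sections are compatible and define the *horizontal section* $s\in\mathcal P_0(k[[t]])$. In the same way one gets $s_n\in\mathcal P_n(k[[t^{p^n}]])$, which pulls back to $s$.

The following criterion is a form of Picard–Vessiot theory.

**Lemma 2.1.** *The homomorphism $\rho$ is surjective if and only if $s^*:\mathcal O(\mathcal P_0)\to k[[t]]$ is injective.*

*Proof.* If $\rho$ has image $G'\ne G$, the pointed torsor reduces to $G'$. Then $s$ factors through a proper closed subscheme of $\mathcal P_0$.

Suppose that $\rho$ is surjective. Frobenius is flat, so the ideals $I_n=\ker s_n^*$ pull back to one another. Now $\mathcal O(\mathcal P_0)$ is the union of the stratified bundles attached to the finite-dimensional subrepresentations of $\mathcal O(G)$. The $I_n$ cut out a stratified subbundle in each. By surjectivity, the fibre of $I_0$ at $x$ is a translation-stable subspace of $\mathcal O(G)$. Its elements vanish at $1$, so it is zero. Hence $I_0=0$. ∎

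In particular, surjectivity is unaffected by extension of the algebraically closed ground field.

### The groups $p(G^\circ)$ and $G/p(G)$

Every unipotent element of $G^\circ$ lies in a connected unipotent subgroup. Hence $p(G^\circ)$ is connected, and $G^\circ/p(G^\circ)$ is a torus with rational character group $M(G)$.

**Lemma 2.2.** *With $H=\pi_0(G)$, one has $\pi_0(G/p(G))=H/p(H)$ and $M(G/p(G))=M(G)^{p(H)}$.*

*Proof.* By Jordan decomposition, a surjection $G\to G'$ maps $p(G)$ onto $p(G')$. This gives the first claim.

For the second, divide by $p(G^\circ)$, so that $G^\circ=T$ is a torus. The subtorus $T_1=[T,p(G)]$ is normal in $G$ and lies in $p(G)$. It satisfies $X^*(T/T_1)=X^*(T)^{p(H)}$. After dividing by $T_1$ we may assume that $p(G)$ centralizes $T$, and we must show that $p(G)$ is finite.

The centre of $p(G)$ has finite index, so its commutator subgroup is finite by Schur's theorem. Its abelianization is unipotent and has a torus as identity component, so it is finite too. ∎

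## 3. Stratified bundles from amalgams

Fix the following data:

* a finite group $E$ with a normal $p$-subgroup $P$;
* a surjection $\alpha:\pi_1(X)\to E/P$;
* finite quasi-$p$ groups $Q_1,\dots,Q_m$, Sylow $p$-subgroups $P_i\subset Q_i$, and embeddings $P_i\hookrightarrow P$.

Let $\Gamma$ be the group obtained by amalgamating each $Q_i$ with $E$ along $P_i$. Let $\epsilon:\Gamma\to E/P$ be the homomorphism that is the projection on $E$ and is trivial on each $Q_i$. Let $K$ be the completed algebraic closure of $k((\varpi))$.

**Theorem 3.1.** *To each algebraic group $G$ over $K$ and each homomorphism $\phi:\Gamma\to G(K)$ one can attach $\rho_\phi:\Pi(X_K)\to G$, functorially in $G$, such that:*

* *(a) the image of $\rho_\phi$ is the Zariski closure of $\phi(\Gamma)$;*
* *(b) $\rho_\phi$ is potentially unramified;*
* *(c) $\rho_\epsilon$ is the base change of $\alpha$;*
* *(d) if $G$ is finite, $\rho_\phi$ maps each inertia group at a puncture into a conjugate of $\phi(E)$.*

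*Proof.* **Step 1: covers of a disc.** Put $Q_0=P_0=P$. For $0\le i\le m$, choose by (F3) a connected $Q_i$-torsor $B_i$ over $\operatorname{Spec}k[z]$.

Pull it back along $z\mapsto z^e$ for a suitable $e$ prime to $p$. It stays connected, since $Q_i$ has no nontrivial quotient of order prime to $p$. By Abhyankar's lemma we may thus assume that its inertia at infinity is a $p$-group.

Over $k((1/z))$ the torsor $B_i$ is then induced from a $P_i$-torsor. That torsor extends to a $P_i$-torsor $B_i'$ over $\mathbb A^1_k$ [Ka, §1.4]. We take $B'_0=B_0$.

Over $K$, let $D=\{|z|\le|\varpi|^{-1}\}$ and $\partial D=\{|z|=|\varpi|^{-1}\}$. Every element of $k((1/z))$ converges on $\partial D$. Hence
$$B_i|_{\partial D}\cong Q_i\times^{P_i}B'_i|_{\partial D}.\tag{1}$$

Moreover, $B_i|_D$ is connected. Indeed, each of its components surjects onto $D$. The part above $|z|\le1$ is connected, because its reduction is the irreducible curve $B_i$.

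**Step 2: discs in $X$.** Choose distinct points $x_0,\dots,x_m\in X(k)\smallsetminus\{x\}$ and local parameters $t_i$ at them. The points of $X_K^{\rm an}$ reducing to $x_i$ form an open unit disc with coordinate $t_i$. Let $D_i$ be its subdisc $|t_i|\le|\varpi|$, identified with $D$ by $z=t_i/\varpi^2$.

The image of $\mathcal O(X_K)$ in $\prod_i\mathcal O(D_i)$ is dense. To see this, take $f_i\in k[t_i]$ and $n\geq 1$. There is $a\in\mathcal O(X)$ with $a\equiv f_i \bmod t_i^n$ in $k[[t_i]]$ for all $i$. Then $|a-f_i|\le|\varpi|^n$ on $D_i$. Taking $K$-linear combinations gives the density.

Let $Y\to X$ be the $E/P$-torsor defined by $\alpha$. It is trivial over $k[[t_i]]$, hence over $D_i$. Fix trivializations. Then $Z_i=E\times^{P_i}B'_i|_{D_i}$ is a lift of $Y|_{D_i}$ to an $E$-torsor.

**Step 3: approximation.** We claim that $Y_K$ lifts to an $E$-torsor $Z$ on $X_K$ whose restriction to each $D_i$ is isomorphic, as a lift, to $Z_i$.

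Filter $P$ by normal subgroups of $E$ with elementary abelian quotients, and lift one step at a time. At each step some lift exists on $X_K$, by projectivity of $\pi_1(X_K)$. The isomorphism classes of lifts form a principal homogeneous set under $H^1(-,\mathcal V)$, where $\mathcal V$ is an $\mathbb F_p$-local system on $X_K$. So it suffices to show that
$$H^1(X_K,\mathcal V)\to\prod_iH^1(\operatorname{Spec}\mathcal O(D_i),\mathcal V)$$
is onto.

Let $M$ be the module of sections of the vector bundle $\mathcal V\otimes\mathcal O$, with its Frobenius $\Phi$. Put $M_i=M\otimes\mathcal O(D_i)$. By Artin–Schreier theory the map in question is
$$M/(\Phi-1)M\to\prod_i M_i/(\Phi-1)M_i.$$
For small $v\in M_i$ the series $-\sum_{n\ge0}\Phi^nv$ converges to a preimage of $v$ under $\Phi-1$. Thus $(\Phi-1)M_i$ is open. By Step 2 the image of $M$ in $\prod M_i$ is dense. The claim follows.

**Step 4: the infinite covering.** Let $W$ be the complement in $\bar X_K^{\rm an}$ of the open discs $D_i\smallsetminus\partial D_i$ for $1\le i\le m$. It contains $D_0$, the point $x$ and the punctures. The sets $W,D_1,\dots,D_m$ form an admissible covering, with $W\cap D_i=\partial D_i$. Let $\bar Z$ be the smooth completion of $Z$.

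We check that $\bar Z|_W$ is connected. The connected curve $\bar Y_K^{\rm an}$ is obtained from $\bar Y_K|_W$ by attaching discs, each along one connected circle. So $\bar Y_K|_W$ is connected. Hence $P$ permutes the components of $\bar Z|_W$ transitively. The component containing the connected $P$-torsor $B_0|_{D_0}$ is $P$-stable, so it is the only one.

By (1) and Step 3, we can glue
$$\Gamma\times^E\bar Z|_W\qquad\text{and}\qquad\Gamma\times^{Q_i}B_i|_{D_i}\quad(1\le i\le m)$$
along $\Gamma\times^{P_i}B'_i|_{\partial D_i}$. The result is a smooth rigid curve $\Omega\to\bar X_K^{\rm an}$ with an action of $\Gamma$.

The connected piece $\bar Z|_W$ meets each connected piece $B_i|_{D_i}$. The component of $\Omega$ containing these pieces is stable under $E$ and all $Q_i$, hence under $\Gamma$. So $\Omega$ is connected. The preimage $\Omega^\circ$ of $X_K^{\rm an}$ is connected as well, being the complement of a discrete analytic subset in a smooth curve.

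**Step 5: descent in two stages.** The group $\Gamma$ has a free normal subgroup $\Gamma_0$ of finite index [Se2, II.2.6]. The same gluing with $\Gamma/\Gamma_0$ in place of $\Gamma$ gives a finite cover of $\bar X_K^{\rm an}$. By rigid GAGA this is a smooth connected projective curve $\bar Y'$. Its part $Y'$ above $X_K$ is étale and Galois over $X_K$, with group $\Gamma/\Gamma_0$.

The finite groups $E$ and $Q_i$ inject into $\Gamma/\Gamma_0$. So $\Omega\to\bar Y'^{\rm an}$ is a $\Gamma_0$-torsor that is trivial above $W$ and above each $D_i$.

Let $V$ be a finite-dimensional $K$-representation of $\Gamma$. The sheaves $V\otimes_K\mathcal O_\Omega^{p^n}$, with the diagonal action, descend to vector bundles on the curves $(\bar Y'_n)^{\rm an}$. By GAGA these form a $\Gamma/\Gamma_0$-equivariant stratified bundle on $\bar Y'$. Its restriction to $Y'$ descends to a stratified bundle $\mathcal E(V)$ on $X_K$.

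The functor $\mathcal E$ is an exact tensor functor. Choose a point of $\bar Z|_W\subset\Omega$ above the base point of $Y$. It identifies the fibre $\mathcal E(V)_x$ with $V$. Tannaka duality now defines $\rho_\phi$, and (b) holds by construction.

For finite $G$, the homomorphism $\rho_\phi$ corresponds to the cover $G\times^\Gamma\Omega$. Over $W$ this is $G\times^E\bar Z$, which proves (d). For $\phi=\epsilon$ it is glued from $\bar Y_K|_W$ and trivial torsors on the $D_i$, using the trivializations of Step 2. It is therefore $\bar Y_K$, which proves (c).

**Step 6: monodromy.** Let $\mathcal F\subset\mathcal E(V)$ be a stratified subbundle. Its pull-back to $\Omega^\circ$ is a subbundle of $V\otimes\mathcal O$. It defines an analytic map from $\Omega^\circ$ to a Grassmannian of $V$.

In the completed local ring at any point, the affine coordinates of this map are $p^n$-th powers for every $n$. So they are constant. Since $\Omega^\circ$ is smooth and connected, the map is constant. Its value is a $\Gamma$-stable subspace $V'\subset V$, and $\mathcal F=\mathcal E(V')$.

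Applying this to graphs of morphisms shows that $\mathcal E$ is fully faithful. Now (a) follows from [DM, Prop. 2.21], applied to the Zariski closure of $\phi(\Gamma)$. ∎

**Corollary 3.2.** *Let $H$ be a finite group, $\bar\beta:\pi_1(X)\to H/p(H)$ a surjection, and $\ell$ a prime, possibly equal to $p$. Then $\bar\beta$ lifts to a surjection $\beta:\pi_1(X)\to H$ with the following property.*

*For every simple $\mathbb F_\ell[H]$-module $S$ on which $p(H)$ acts nontrivially, $\beta$ lifts to a surjection $\pi_1(X)\to S\rtimes H$ that maps each inertia group into a conjugate of $H$.*

*Proof.* Put $Q=p(H)$, and let $P$ be a Sylow $p$-subgroup of $Q$. By the Frattini argument, $N_H(P)/P\to H/Q$ is onto. By (F1), lift $\bar\beta$ to $\alpha:\pi_1(X)\to N_H(P)/P$. Write its image as $E/P$. Then $H=EQ$.

Let $S_2,\dots,S_m$ be the modules in the statement, up to isomorphism. By simplicity, $S_j^Q=0$ and $[S_j,Q]=S_j$. Put $Q_1=Q$, and for $j\ge2$ put
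$$Q_j=S_j\rtimes Q\ \text{ if }\ell\ne p,\qquad Q_j=Q\ \text{ if }\ell=p.$$
All the $Q_i$ are quasi-$p$ with Sylow $p$-subgroup $P$. Form the amalgam $\Gamma$. Let $\phi:\Gamma\to H$ be given by the inclusion of $E$ and the projections $Q_i\to Q$.

For $j\ge2$ define a lift $\phi_j:\Gamma\to S_j\rtimes H$ of $\phi$ as follows.

* On $E$ and on $Q_i$ for $i\ne j$, it equals $\phi$.
* If $\ell\ne p$, it is the inclusion on $Q_j$.
* If $\ell=p$, choose $0\ne v\in S_j^P$, and let it be $q\mapsto vqv^{-1}$ on $Q_j$.

These maps agree on $P$. The image of $\phi_j$ strictly contains $H$, which is a maximal subgroup of $S_j\rtimes H$. So $\phi_j$ is onto. Theorem 3.1 now gives the required covers over $K$.

These finitely many pointed covers are defined over a finitely generated $k$-subalgebra $R\subset K$. So are their completions, the maps between them, and the identification of the $H/Q$-cover with that of $\bar\beta$. After enlarging $R$, the completions are smooth with geometrically connected fibres, and their points at infinity form disjoint sections. Specialize at a $k$-point of $\operatorname{Spec}R$. This preserves connectedness and inertia groups. ∎

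## 4. Tori

Let $\beta:\pi_1(X)\to H$ be a surjection onto a finite group, with Galois cover $Y\to X$. Let $J$ be the Jacobian of $\bar Y$. For any prime $\ell$, put $T_\ell J=\varprojlim J(k)[\ell^n]$ and $V_\ell J=T_\ell J\otimes\mathbb Q$. Let $\Delta$ be the group of divisors of degree zero supported on $\bar Y\smallsetminus Y$. For $C=Y$ or $\bar Y$, put
$$\Lambda(C)=\operatorname{Hom}(\Pi(C),\mathbb G_m)\otimes\mathbb Q.$$

The next lemma is essentially known; compare [MP1, §7] and [dS].

**Lemma 4.1.** *There are exact sequences of $\mathbb Q[H]$-modules, compatible with pull-back to further covers:*
$$0\to\Lambda(\bar Y)\to\Lambda(Y)\to\Delta\otimes(\mathbb Q_p/\mathbb Q)\to0,$$
$$0\to V_pJ\to\Lambda(\bar Y)\to J(k)\otimes\mathbb Q\to0 .$$

*Proof.* Identify each $Y_n$ with $Y$ as an abstract scheme. A stratified line bundle is then a sequence of line bundles $L_n$ with isomorphisms $\sigma_n:L_{n+1}^{\otimes p}\to L_n$.

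Extend each $L_n$ to a line bundle $\bar L_n$ of degree zero on $\bar Y$. Let $\delta_n\in\Delta$ be the divisor of $\sigma_n$. Replacing $\bar L_n$ by $\bar L_n(b_n)$ changes $\delta_n$ by $b_n-pb_{n+1}$. So $\sum p^n\delta_n$ has a well-defined class in $\Delta\otimes(\mathbb Z_p/\mathbb Z)$.

Every class arises, since $J(k)$ is $p$-divisible. If the class vanishes, then $b_n=-\sum_{i\ge n}p^{i-n}\delta_i$ lies in $\Delta$. This is the unique choice making all $\delta_n$ zero. So the class vanishes exactly when the stratified bundle extends to $\bar Y$, and the extension is unique. This gives the first sequence.

Since $k^*$ is $p$-divisible, stratified line bundles on $\bar Y$ are classified by $\varprojlim(J(k),p)$. This group is an extension of $J(k)$ by $T_pJ$, which gives the second sequence. ∎

Let $V$ be a simple $\mathbb Q[H]$-module, with central idempotent $e_V$. We say that $V$ *appears in* a $\mathbb Q[H]$-module $N$ if $e_VN\ne0$. Recall that $V$ is self-dual.

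**Lemma 4.2.** *If $k\neq\overline{\mathbb F}_p$, let $\ell$ be any prime different from $p$. If $k=\overline{\mathbb F}_p$, let $\ell=p$. Then:*

* *$V$ appears in $\Lambda(\bar Y)$ if and only if it appears in $V_\ell J$;*
* *$V$ appears in $\Lambda(Y)$ if and only if it appears in $H^1_c(Y,\mathbb Q_\ell)$.*

*Whenever $V$ appears in $\Lambda(\bar Y)$ or $\Lambda(Y)$, its multiplicity there is infinite.*

*Proof.* Let $J_V\subset J$ be the image of a nonzero multiple of $e_V$ lying in $\mathbb Z[H]$. Then $e_V\Lambda(\bar Y)$ is an extension of $J_V(k)\otimes\mathbb Q$ by $V_pJ_V$.

If $k\neq\overline{\mathbb F}_p$, this is zero when $J_V=0$ and infinite-dimensional otherwise, by (F4). If $k=\overline{\mathbb F}_p$, then $J(k)$ is torsion. In that case $e_V\Lambda(\bar Y)=e_VV_pJ$, which is zero or infinite-dimensional over $\mathbb Q$. This settles $\bar Y$.

For $Y$, note that $\mathbb Q_p/\mathbb Q$ is infinite-dimensional over $\mathbb Q$. Also $H^1_c(Y,\mathbb Q_\ell)$ is an extension of $(V_\ell J)^\vee$ by $(\Delta\otimes\mathbb Q_\ell)^\vee$. Now use the first sequence of Lemma 4.1. ∎

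**Lemma 4.3.** *Let $T$ be a torus with an action of $H$. If all constituents of $X^*(T)\otimes\mathbb Q$ appear in $\Lambda(Y)$, then $\beta$ lifts to a surjection $\Pi(X)\to T\rtimes H$. If they all appear in $\Lambda(\bar Y)$, the lift can be chosen potentially unramified.*

*Proof.* By Lemma 4.2 there is an equivariant injection $\iota:X^*(T)\otimes\mathbb Q\to\Lambda(Y)$. After multiplying $\iota$ by a positive integer, we may assume that it comes from a stratified $T$-torsor $\mathcal L$ on $Y$.

The group $H$ acts on such torsors through its actions on $Y$ and $T$. The contracted product of the torsors $h(\mathcal L)$, for $h\in H$, is $H$-equivariant by permutation of the factors. It is therefore a stratified $T\rtimes H$-torsor on $X$ lifting $Y$.

On characters this product induces the injective map $|H|\iota$. So $\Pi(Y)\to T$ is onto, and hence so is $\Pi(X)\to T\rtimes H$. For the last assertion, choose $\mathcal L$ on $\bar Y$. ∎

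## 5. Connected quasi-$p$ kernels

**Proposition 5.1.** *Let $N\subset G$ be a closed connected normal quasi-$p$ subgroup. Let $\rho:\Pi(X)\to G$ be a homomorphism whose composite to $G/N$ is surjective. Then there is a surjection $\Pi(X)\to G$ with the same composite to $G/N$.*

*Proof.* Let $(\mathcal P_n,\sigma_n)$ be the pointed torsor of $\rho$. Let $\mathcal N_n=\mathcal P_n\times^GN$, where $G$ acts on $N$ by conjugation. This smooth affine group scheme over $X_n$ acts on $\mathcal P_n$ by torsor automorphisms. The action is simply transitive on the fibres of $\mathcal P_n\to\mathcal P_n/N$. Put
$$\mathcal U_n=\{u\in\mathcal N_n(X_n):u(x)=1\}.$$

**Step 1: $\mathcal U_n$ is Zariski dense in the generic fibre of $\mathcal N_n$.**

Let $F=k(X_n)$. The generic fibre $\mathcal N_F$ becomes isomorphic to $N$ over a separable extension of $F$. The twist of $R_u(N)$ is a split unipotent $F$-group, since splitness descends through separable extensions [CGP, Thm. B.3.4].

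The quotient of $\mathcal N_F$ by this subgroup is semisimple, because $N$ is quasi-$p$. It is quasi-split, because $F$ is a $C_1$ field [BSp, 8.6]. So it is generated by the split unipotent radicals of two opposite Borel $F$-subgroups.

Their preimages in $\mathcal N_F$ are split unipotent, hence are affine spaces as varieties, and they generate $\mathcal N_F$. A sufficiently long product map therefore gives a dominant morphism $\psi:\mathbb A^b_F\to\mathcal N_F$ with $\psi(0)=1$.

Choose finitely many generators of the $\mathcal O(X_n)$-algebra $\mathcal O(\mathcal N_n)$ that vanish on the identity section. Their pull-backs under $\psi$ are polynomials over $F$ without constant term. Choose a nonzero ideal $\mathfrak a\subset\mathcal O(X_n)$ that multiplies all their coefficients into the maximal ideal of $x$ in $\mathcal O(X_n)$. Then $\psi$ maps $\mathfrak a^{\oplus b}$ into $\mathcal U_n$. As $\mathfrak a$ is infinite, $\mathfrak a^{\oplus b}$ is dense in $\mathbb A^b_F$. This proves Step 1.

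**Step 2: removing one relation.**

For $u\in\mathcal U_n$, replace $\sigma_n$ by $u\circ\sigma_n$. Call this a *modification at level $n$*. It leaves the pointed stratified $G/N$-torsor unchanged. It replaces the horizontal section $s$ by $us$, and
$$us\equiv s\pmod{t^{p^n}}.\tag{2}$$

We claim that for any $n$ and any nonzero $f\in\mathcal O(\mathcal P_0)$, there is $u\in\mathcal U_n$ with $f(us)\ne0$.

By Lemma 2.1, the map $\mathcal O(\mathcal P_0/N)\to k((t))$ defined by $s$ is injective. By flatness, so is
$$\mathcal O(\mathcal P_0)\to\mathcal O(\mathcal P_0)\otimes_{\mathcal O(\mathcal P_0/N)}k((t)).$$
The target is the coordinate ring of the fibre through $s$. The map $u\mapsto us$ identifies this fibre with $\mathcal N_F\otimes_Fk((t))$. So $f$ is a nonzero function on this smooth group. A dense set of rational points stays dense after field extension, so Step 1 proves the claim.

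**Step 3: passage to the limit.**

Let $A\subset\mathcal O(\mathcal P_0)$ be a finite-dimensional $k$-subspace, and put $A'=A\cap\ker s^*$. For all large $n$,
$$A'=\{f\in A: f(s)\equiv0\bmod t^{p^n}\}.$$
By (2), after a modification at such a level the kernel on $A$ is contained in $A'$. If $A'\neq0$, Step 2 lets us make it strictly smaller.

Thus finitely many modifications, at levels as large as we like, make $s^*$ injective on $A$. It is then injective on $A$ modulo $t^{p^n}$ for some $n$. By (2), all later modifications at levels $\ge n$ preserve this.

Write $\mathcal O(\mathcal P_0)$ as an increasing union of finite-dimensional subspaces $A_1\subset A_2\subset\cdots$. Treat them in turn, using strictly increasing and sufficiently large levels. Each $\sigma_n$ is changed at most once, so there is a limit torsor. Its horizontal section is the $t$-adic limit of the successive sections, and evaluation at it is injective on every $A_j$. Lemma 2.1 finishes the proof. ∎

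## 6. Realizing a group over a given finite cover

**Theorem 6.1.** *Let $H=\pi_0(G)$, and let $\beta:\pi_1(X)\to H$ be a surjection with Galois cover $Y$.*

* *(a) $\beta$ lifts to a surjection $\Pi(X)\to G$ if and only if every constituent of $M(G)$ appears in $\Lambda(Y)$.*
* *(b) Suppose that $k$ has infinite transcendence degree over $\mathbb F_p$ and that $G^\circ$ is reductive. Then $\beta$ lifts to a potentially unramified surjection $\Pi(X)\to G$ if and only if every constituent of $M(G)$ appears in $\Lambda(\bar Y)$.*

*Proof.* **Necessity.** Let $\mathcal P$ be the torsor of a surjective lift. Then $\mathcal P\to\mathcal P/G^\circ=Y$ is a stratified $G^\circ$-torsor with the same horizontal section. By Lemma 2.1, $\Pi(Y)\to G^\circ$ is onto. Pushing out along characters gives an $H$-equivariant injection $M(G)\to\Lambda(Y)$.

If the lift is potentially unramified, the image of $M(G)$ in $\Delta\otimes(\mathbb Q_p/\mathbb Q)$ vanishes after pull-back to a finite cover. That pull-back is injective. So $M(G)\subset\Lambda(\bar Y)$.

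**Sufficiency in (a).** Let $T_0$ be a maximal torus of $G^\circ$. Its normalizer meets every component of $G$. By (F2), the normalizer contains a finite group $\tilde H$ mapping onto $H$. By (F1), $\beta$ lifts to $\tilde\beta:\pi_1(X)\to\tilde H$.

By Maschke's theorem there is an $\tilde H$-stable subtorus $T\subset T_0$ mapping isogenously onto $G^\circ/p(G^\circ)$. Then $\tilde H$ acts on $T$ through $H$, and $X^*(T)\otimes\mathbb Q=M(G)$. Lemma 4.3 and $\tilde\beta$ give a homomorphism
$$\Pi(X)\to(T\rtimes H)\times_H\tilde H=T\rtimes\tilde H .$$
Its image has dimension $\dim T$, so it contains $T$.

Compose with the multiplication map $T\rtimes\tilde H\to G$. We get a lift of $\beta$ that surjects onto $G/p(G^\circ)$. Now apply Proposition 5.1 with $N=p(G^\circ)$.

**Sufficiency in (b).** Let $\Sigma$ be the derived group of $G^\circ$. Choose a split $\mathbb F_p$-form of $\Sigma$ and opposite Borel subgroups over $\mathbb F_p$, with unipotent radicals $U$ and $U^-$.

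The normalizer $N_G(U)$ meets every component of $G$. As above, $\beta$ lifts to a homomorphism $\tilde\beta$ into a finite subgroup of $N_G(U)$. Let $\tilde H$ be its image.

For each simple root $a$, let $\psi_a:\mathrm{SL}_2\to\Sigma$ be the associated homomorphism over $\mathbb F_p$. Write $u^\pm(c)$ for the upper and lower elementary matrices in $\mathrm{SL}_2$. Choose $\tau\in k$ transcendental over $\mathbb F_p$.

Let $P\subset U(k)$ be generated by the $\tilde H$-conjugates of $U(\mathbb F_p)$ and of the elements $\psi_a(u^+(\tau))$. It is finitely generated, nilpotent and of $p$-power exponent. So it is a finite $p$-group. Put
$$E=P\rtimes\tilde H,\qquad Q=\langle U(\mathbb F_p),U^-(\mathbb F_p)\rangle,\qquad\Gamma=E*_{U(\mathbb F_p)}Q .$$
The group $Q\subset\Sigma(\mathbb F_p)$ is quasi-$p$, with Sylow $p$-subgroup $U(\mathbb F_p)$.

We claim that the natural map $\phi:\Gamma\to\Sigma\rtimes\tilde H$ has dense image. The images of the $\psi_a$ generate $\Sigma$. So it suffices to show that the closure $L$ of $\langle u^+(1),u^+(\tau),u^-(1)\rangle$ is $\mathrm{SL}_2$.

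The element $u^+(\tau)u^-(1)$ has trace $2+\tau$, hence infinite order. So $L^\circ\ne1$. Suppose that $L\ne\mathrm{SL}_2$. Then $L^\circ$ is solvable, and its fixed points on $\mathbb P^1$ form an $L$-stable set with one or two elements. The only orbit of $u^+(\mathbb F_p+\mathbb F_p\tau)$ with at most two elements is $\{\infty\}$. But $u^-(1)$ moves $\infty$. This contradiction proves the claim.

Theorem 3.1, with $\alpha=\tilde\beta$, now gives a potentially unramified surjection $\Pi(X_K)\to(\Sigma\rtimes\tilde H)_K$ lifting $\tilde\beta$.

We transfer it to $k$. The pointed curve $X$, the group $\Sigma\rtimes\tilde H$ and the cover of $\tilde\beta$ are defined over an algebraically closed field $k_0\subset k$ of finite transcendence degree. The stratified torsor, the curve $\bar Y'$ and the extension of the torsor to $\bar Y'$ involve only countably many coefficients. So they are defined over a countable algebraically closed field $k_1$ with $k_0\subset k_1\subset K$.

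By hypothesis, $k_1$ embeds in $k$ over $k_0$. Base change along this embedding. By Lemma 2.1 we obtain a potentially unramified surjection $\rho_1:\Pi(X)\to\Sigma\rtimes\tilde H$ lifting $\tilde\beta$.

Let $T$ be the maximal central torus of $G^\circ$, so that $X^*(T)\otimes\mathbb Q=M(G)$. Lemma 4.3 gives a potentially unramified surjection $\rho_2:\Pi(X)\to T\rtimes H$ lifting $\beta$. Together, $\rho_1$ and $\rho_2$ define a potentially unramified homomorphism
$$\Pi(X)\to(\Sigma\times T)\rtimes\tilde H.$$
The identity component of its image surjects onto $\Sigma$, so its derived group is $\Sigma\times1$. It also surjects onto $T$, so it equals $\Sigma\times T$. Hence the homomorphism is onto. Compose it with the surjection $(\Sigma\times T)\rtimes\tilde H\to G$. ∎

## 7. Proofs of the main theorems

Put $H=\pi_0(G)$, $\bar H=H/p(H)$ and $L=G/p(G)$. Then $L^\circ$ is a torus and $\pi_0(L)=\bar H$.

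### Theorem A, (1)⇔(2), and Theorem C

One direction is trivial in each statement. For the other, take a surjection $\Pi(X)\to L$. Let $\bar\beta:\pi_1(X)\to\bar H$ be the induced surjection, with cover $Y_0$. Choose a prime $\ell\nmid p|H|$. Let $\beta$ be given by Corollary 3.2, with cover $Y$. Let $V$ be a constituent of $M(G)$.

*Case 1: $p(H)$ acts trivially on $V$.* By Lemma 2.2, $V$ is a constituent of $M(L)$. By Theorem 6.1 it appears in $\Lambda(Y_0)$. Since $H^1_c(Y_0,\mathbb Q_\ell)$ injects into $H^1_c(Y,\mathbb Q_\ell)$, Lemma 4.2 shows that $V$ appears in $\Lambda(Y)$.

In the situation of Theorem C, the surjection onto $L$ is potentially unramified. Then $V$ appears in $\Lambda(\bar Y_0)$. The same argument with Tate modules shows that it appears in $\Lambda(\bar Y)$.

*Case 2: $p(H)$ acts nontrivially on $V$.* Then $V^{p(H)}=0$. Let $S$ be a simple summand of the reduction mod $\ell$ of an $H$-stable lattice in $V$. Since $\ell\nmid|H|$, we have $S^{p(H)}=0$. Also $e_V$ is $\ell$-integral and acts as the identity on $S$.

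Corollary 3.2 gives a connected $S\rtimes H$-cover of $X$ dominating $Y$, whose inertia groups meet $S$ trivially. Its completion is an étale $S$-cover of $\bar Y$. So $S$ is an equivariant quotient of $T_\ell J$, and $e_VT_\ell J\neq0$. By Lemma 4.2, $V$ appears in $\Lambda(\bar Y)\subset\Lambda(Y)$.

Theorem 6.1(a) now gives (2)⇒(1), and Theorem 6.1(b) gives Theorem C. ∎

### Theorem A, (2)⇔(3)

Put $T=L^\circ$. By (F1), surjections $\pi_1(X)\to\bar H$ correspond to surjections $F_d\to\bar H$. Let $Y$ be the cover and $R\subset F_d$ the kernel. For $\ell\neq p$ we have $H^1(Y,\mathbb Q_\ell)=\operatorname{Hom}(R,\mathbb Q_\ell)$ as $\bar H$-modules. By Poincaré duality, Lemma 4.2 and Theorem 6.1, condition (2) is equivalent to:

> $(*)$ There is a surjection $F_d\to\bar H$, with kernel $R$, such that every constituent of $X^*(T)\otimes\mathbb Q$ appears in $R^{\rm ab}\otimes\mathbb Q$.

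Since $k\ne\overline{\mathbb F}_p$, the group $k^*$ has infinite rank. So $\operatorname{Hom}(R,k^*)\otimes\mathbb Q$ is a sum of infinitely many copies of the dual of $R^{\rm ab}\otimes\mathbb Q$. The condition on constituents in $(*)$ therefore says that there is an equivariant injection
$$\iota:X^*(T)\otimes\mathbb Q\to\operatorname{Hom}(R,k^*)\otimes\mathbb Q .$$

Suppose that $\phi:F_d\to L(k)$ has dense image. Then $F_d\to\bar H$ is onto and $\phi(R)$ is dense in $T$. So $\chi\mapsto\chi\circ\phi|_R$ gives such an injection.

Conversely, assume $(*)$. After scaling, $\iota$ comes from a homomorphism $c:R\to T(k)$. Let $z:F_d\to T(k)$ be a $1$-cocycle representing the corestriction of $c\in H^1(R,T(k))$. Its restriction to $R$ is $\prod_{h\in\bar H}h\cdot c$. This induces $|\bar H|\iota$ on characters, so it has dense image in $T$.

By (F2), lift $F_d\to\bar H$ to a homomorphism $\phi_0:F_d\to L(k)$ with finite image. Then $w\mapsto z(w)\phi_0(w)$ is a homomorphism $F_d\to L(k)$ that surjects onto $\bar H$. It agrees with $z$ on $\ker\phi_0$, which has finite index in $R$. So its image is dense in $L$. ∎

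The explicit forms of (3) given in §1 follow from $(*)$. For $d=0$ the group $R$ is trivial. For $d\geq1$ one uses Gaschütz's formula $R^{\rm ab}\otimes\mathbb Q\cong\mathbb Q\oplus\mathbb Q[\bar H]^{d-1}$.

### Theorem B

Let $k=\overline{\mathbb F}_p$. For a local system of finite abelian $p$-groups on $X$, the groups $H^i_c$ vanish unless $i=1$. For $i=0$ this holds because $X$ is not proper. For $i\ge2$ it holds because $\bar X$ has $p$-cohomological dimension at most $1$ [SGA4, X 5.2]. So $H^1_c(X,-)$ is exact on such local systems.

Let $\beta:\pi_1(X)\to H$ be a surjection with cover $Y$. Let $V$ be a simple $\mathbb Q[H]$-module with stable lattice $V_{\mathbb Z}$. By exactness, $H^1_c(X,V_{\mathbb Z}\otimes\mathbb Z_p)$ is free over $\mathbb Z_p$, of rank $\dim H^1_c(X,\bar V)$. After inverting $p$ it becomes $(H^1_c(Y,\mathbb Q_p)\otimes V)^H$. Lemma 4.2 therefore gives
$$V\text{ appears in }\Lambda(Y)\iff H^1_c(X,\bar V)\ne0.\tag{3}$$
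The necessity in Theorem B follows from this equivalence and Theorem 6.1(a).

Conversely, let $\bar\beta:\pi_1(X)\to\bar H$ satisfy the condition of the theorem. Choose $\beta$ by Corollary 3.2 with $\ell=p$. The critical constituents of $M(G)$ appear in $\Lambda(Y)$, by hypothesis and (3).

Let $V$ be a constituent that is not critical. Then $\bar V$ has a simple summand $S$ on which $p(H)$ acts nontrivially. The lift $\pi_1(X)\to S\rtimes H$ given by Corollary 3.2 defines a class in $H^1(X,S)$.

This class is nonzero because the lift is surjective. It vanishes on the inertia group $I_y$ at each puncture $y$, because $I_y$ maps into a conjugate of $H$. The exact sequence
$$H^1_c(X,S)\to H^1(X,S)\to\bigoplus_yH^1(I_y,S)$$
shows that $H^1_c(X,S)\ne0$. By (3), $V$ appears in $\Lambda(Y)$. Theorem 6.1(a) now shows that $G$ occurs.

Finally, if $G$ is quasi-$p$ then $\bar H=1$, and $\bar V$ is a trivial module for every critical $V$. We have $\dim H^1_c(X,\mathbb F_p)=\gamma+r-1$, where $\gamma$ is the $p$-rank of $\bar X$. This gives the last assertion. ∎
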